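\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}

\title{Construction of 3-Dimensional Triangulations\\ that Cannot Be Flipped to the Canonical One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finite set of points in general position in $\R^3$ whose triangulations are not all related by geometric bistellar flips. This answers in the negative a question going back to Edelsbrunner, Preparata and West and to Joe. The same holds in every dimension $d\geqslant3$, and the number of flip classes can be exponential in the number of points. We deduce that every closed hyperbolic 3-manifold has a geodesic triangulation from which no sequence of geometric two-to-three and three-to-two moves leads to the Delaunay decomposition. The obstruction is a finite family of almost flat tetrahedra, each of which is held in place by two others.

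\vspace{4pt}
\noindent MSC(2020): 52B55 (primary), 57Q15, 57K32, 68U05 (secondary).
\end{abstract}

\tableofcontents

\section*{Introduction}

The procedure of Weeks~\cite{We} for recognizing a cusped hyperbolic 3-manifold, and its extension by Frigerio and Petronio~\cite{FP} to manifolds with geodesic boundary, work by local improvement. One takes a geometric triangulation and applies two-to-three and three-to-two moves until its lifting to Minkowski space is convex. As pointed out in~\cite{FP}, success is not guaranteed, because a move which is combinatorially possible need not be geometric. One might hope that only the greedy choice of the moves is to blame. In the projective model, whether a move is geometric depends only on the relative position of five points. So behind this hope lies a basic question of affine geometry: \emph{can any two triangulations of a finite subset of $\R^3$ be joined by such moves?} We show that they cannot.

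Call a triangulation of a point set \emph{full} if it uses all the points. We allow all geometric bistellar moves, or \emph{flips}, including those which remove or reinsert a point of the set.

\begin{teo}\label{main}
For every $d\geqslant3$ there is a finite set in general position in $\R^d$ having a full triangulation which cannot be joined by flips to the Delaunay triangulation, nor to any other regular triangulation. Moreover there is $\kappa>0$ such that, for arbitrarily large $n$, some such set has $n$ points and its full triangulations fall into at least $2^{\kappa n}$ flip classes.
\end{teo}

\begin{teo}\label{hyp}
Every closed hyperbolic $3$-manifold has a geodesic triangulation which no sequence of geometric moves turns into the Delaunay decomposition of its vertex set, or into a subdivision of it.
\end{teo}

Here is how these statements relate to earlier work:
\begin{itemize}
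\item In the plane the flip graph is connected, by Lawson~\cite{La}. In $\R^3$ Joe~\cite{Jo} showed that greedy flipping can get stuck. The question of connectivity was raised in~\cite{EPW,Jo} and is Problem~28 of~\cite{TOPP}. Santos found disconnected flip graphs in dimensions $6$ and $5$~\cite{Sa1,Sa2}, and in general position in dimension $6$~\cite{Sa3}. To our knowledge dimensions $3$ and $4$ had remained open, with or without general position; see~\cite{DRS,Sa3}. Theorem~\ref{main} settles both;
\item On closed hyperbolic surfaces, flipping always reaches the Delaunay triangulation~\cite{DST}. In dimension $3$, geodesic triangulations are related by geometric moves if one may create new vertices at will~\cite{KP}. Theorem~\ref{hyp} shows that this freedom is needed in every closed hyperbolic 3-manifold;
\item For ideal triangulations, Benway~\cite{Be} has shown that the graph of geometric moves is disconnected for infinitely many cusped manifolds, by exhibiting triangulations with no move at all. This is a phenomenon of the whole manifold, whereas our obstruction fits in an arbitrarily small ball.
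\end{itemize}
Our points are not in convex position. We therefore make no claim on that special case of the question, nor on triangulations whose vertices are all ideal or ultra-ideal, as those of~\cite{FP} are.

Following the strategy of Santos, we look for a family of simplices that no flip can destroy. The mechanism is the following. A tetrahedron which is very close to a plane quadrilateral can be removed only by a three-to-two move along one of its diagonals, and this move is unavailable if the diagonal is a side of another such tetrahedron. We first build a block in which all diagonals but three are protected in this way, while many sides are left unused. We then arrange nine blocks so that they protect each other. The block is made of classical ingredients, namely Maxwell's reciprocal figures, the Cayley trick~\cite{HRS} and Minty's parameterization of a monotone relation~\cite{Mi}. Its boundary is a twisted prism like that of Sch\"onhardt~\cite{Sc}. No computer calculation is involved.

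Each section opens with a short account of its contents and of the statements needed later.

\section{Thin tetrahedra and locks}\label{sec:locks}

In this section we describe the obstruction, and we reduce its construction to that of a degenerate triangulation in which some tetrahedra are exactly flat. The essential points are Definitions~\ref{def:lock} and~\ref{def:model} and Propositions~\ref{prop:lock} and~\ref{prop:thicken}.

\paragraph{Flips}
Let $V\subset\R^d$ be a finite set in \emph{general position}, that is, with no $d+1$ points in a hyperplane. A \emph{triangulation} of $V$ is a geometric simplicial complex with vertices in $V$ whose union is the convex hull of $V$. We identify simplices with their vertex sets.

A set $Z\subset V$ of $d+2$ points satisfies an affine relation, unique up to a factor, whose coefficients are all non-zero. Their signs split $Z$ as $Z_+\sqcup Z_-$, and $Z$ has the two triangulations
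$$\{Z\setminus\{z\}:\ z\in Z_+\},\qquad \{Z\setminus\{z\}:\ z\in Z_-\}.$$
If a triangulation of $V$ contains one of them, replacing it by the other is a \emph{flip}. For $d=3$ we get the two-to-three move, the one-to-four move, and their inverses.

A triangulation is \emph{regular} if it is the projection of the lower faces of the convex hull of a lifting of $V$ to $\R^{d+1}$. The Delaunay triangulation is the full one given by the heights $|x|^2$, slightly perturbed if there are ties. We will use two known results.

\begin{teo}[{\cite[Chapter 7]{GKZ}, \cite[Chapter 5]{DRS}}]\label{gkz}
Any two regular triangulations of $V$ are joined by a sequence of flips.
\end{teo}

\begin{teo}[{Bing's extension theorem, \cite[Theorem I.2.A]{Bi}}]\label{bing}
Every finite geometric simplicial complex in $\R^3$ is a subcomplex of a rectilinear triangulation of $\R^3$.
\end{teo}

In the second statement new vertices are allowed, but no simplex of the given complex is subdivided. Adding the boundary of a surrounding tetrahedron to the complex, we can extend it to a triangulation of that tetrahedron with unsubdivided boundary.

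\paragraph{Locks}
Until Section~\ref{sec:graphs} we take $d=3$.

\begin{defn}\label{def:lock}
Let $\sigma\subset V$ be a tetrahedron with a distinguished pair of opposite edges, called its \emph{diagonals}. We call $\sigma$ \emph{thin} in $V$ if, for every $c\in V\setminus\sigma$, the affine relation on $\sigma\cup\{c\}$ has one sign at both ends of the first diagonal and the opposite sign at both ends of the second.

A \emph{lock} in $V$ is a non-empty family $\calL$ of thin tetrahedra such that, for each $\sigma\in\calL$ and each diagonal $e$ of $\sigma$, some $\sigma'\in\calL$ has exactly the two ends of $e$ in common with $\sigma$.
\end{defn}

\begin{prop}\label{prop:lock}
If a triangulation $\calT$ of $V$ contains a lock $\calL$, so does every triangulation obtained from $\calT$ by a flip.
\end{prop}

\begin{proof}
Suppose that a flip removes $\sigma\in\calL$. It takes place on a set $Z=\sigma\cup\{c\}$. Let $q,s$ be the ends of the diagonal having the same sign as $c$, and let $p,r$ be the ends of the other one. The tetrahedra removed are $Z\setminus\{c\}=\sigma$, $Z\setminus\{q\}$ and $Z\setminus\{s\}$. Any two of them share a triangle containing $pr$. So they close up around $pr$, and no other tetrahedron of $\calT$ contains this edge. But each of the three has at least three vertices in common with $\sigma$, while $\calL\subset\calT$ has an element meeting $\sigma$ in $pr$ only. This is a contradiction.
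\end{proof}

\begin{cor}\label{cor:regular}
No regular triangulation of $V$ contains a lock.
\end{cor}

\begin{proof}
If one did, all would contain the same lock, by Theorem~\ref{gkz}. But any given $\sigma$ is missing from a regular triangulation in which some point $c\notin\sigma$ is lifted low enough.
\end{proof}

\paragraph{Flat models}
An oriented set of four points of $\R^3$ has a signed volume, which may vanish.

\begin{defn}\label{def:model}
A \emph{flat model} in a tetrahedron $\Omega$ consists of a finite set $V$, made of the vertices of $\Omega$ and of interior points, and of a family of oriented abstract tetrahedra covering $V$, such that:
\begin{enumerate}
\item The sum of their boundaries, as a simplicial chain, is $\partial\Omega$;
\item Each of them either has positive volume or is \emph{flat}, meaning that its vertices are those of a strictly convex plane quadrilateral in the interior of $\Omega$. At least one is flat;
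\item For each diagonal of a flat tetrahedron $\sigma$, another flat tetrahedron has exactly the ends of this diagonal in common with $\sigma$;
\item The interior points can be given velocities so that the volume of every flat tetrahedron has positive derivative;
\item The plane of a flat tetrahedron contains no other point of $V$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:thicken}
An arbitrarily small motion of the interior points turns a flat model into a full triangulation of a set in general position, in which the formerly flat tetrahedra form a lock.
\end{prop}

\begin{proof}
Move the points for a short time with the velocities of (4), and then by a much smaller amount into general position. All volumes are now positive. By (1), a generic point of $\Omega$ lies in exactly one tetrahedron, so the tetrahedra cover $\Omega$ and have disjoint interiors. If two of them did not meet in a common face, there would be an affine relation with $Z_+$ in one and $Z_-$ in the other. By general position, a vertex of one would be interior to the other, or an edge of one would cross a face of the other transversely. In both cases the interiors would meet. So we have a triangulation.

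Let $\sigma$ be flat before the motion, and let $c\notin\sigma$. By (5) the affine relation on $\sigma\cup\{c\}$ is unique up to a factor. It is the one expressing that the diagonals of $\sigma$ cross, so it has the signs required in Definition~\ref{def:lock}. These signs survive a small motion. Hence $\sigma$ becomes thin, and (3) gives a lock.
\end{proof}

\section{Twisted blocks}\label{sec:blocks}

In this section we build the basic piece of our flat model. It is a ball which satisfies condition (3) of Definition~\ref{def:model} except at three edges of its boundary. We will need Lemmas~\ref{lem:sphere} and~\ref{lem:diagonals}, which describe the block, and Lemma~\ref{lem:room}, which says from which directions the three exceptional edges can be reached.

\paragraph{Reciprocal figures}
Fix a basis $p_1,p_2,p_3$ of $\R^3$, with coordinates $x_1,x_2,x_3$ and indices taken modulo $3$. Let $\Theta$ be the triangle $p_1p_2p_3$ and let $E=\{x_1+x_2+x_3=0\}$ be the parallel vector plane. Give $E$ any Euclidean metric, orient it by $(p_2-p_1,p_3-p_1)$, and let $J$ be its rotation by $\pi/2$.

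The datum for a block is a triangulation $\calD$ of $\Theta$, together with a convex function $\varphi$ on $\Theta$ whose maximal domains of linearity are the triangles of $\calD$. We assume that $\calD$ has interior vertices and that the sides of $\Theta$ are not subdivided. For $a\in\Theta$ set
$$\partial\varphi(a)=\{c\in E:\ \varphi(a')\geqslant\varphi(a)+\langle c,a'-a\rangle\ \text{ for all }a'\in\Theta\}.$$
Adding two of the defining inequalities we find
\begin{equation}\label{monotone}
\langle a-a',c-c'\rangle\geqslant0\qquad\text{for }c\in\partial\varphi(a),\ c'\in\partial\varphi(a'),
\end{equation}
with equality only if $c$ and $c'$ both lie in $\partial\varphi(a)\cap\partial\varphi(a')$.

The sets $\partial\varphi(a)$ form the subdivision of $E$ dual to $\calD$. A triangle $f$ corresponds to the gradient $c_f$ of $\varphi$ on $f$. An edge $e$ corresponds to a set $e^*$ orthogonal to it, which is a segment if $e$ is interior, and a half-line in the outward direction if $e$ is a side of $\Theta$. A vertex corresponds to a convex polygon, unbounded for $p_1,p_2,p_3$.

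Choose a point $c_i$ far out on the half-line dual to $p_ip_{i+1}$. We regard $i$ as the name of an \emph{outer face} lying across this side, so that every edge has two faces. Cut the polygon $\partial\varphi(p_i)$ along the segment $c_{i-1}c_i$ and keep the bounded part. Each vertex $a$ of $\calD$ now has a bounded strictly convex polygon $C_a$, and these polygons tile the triangle $c_1c_2c_3$. Triangulate each of them by diagonals.

Set $b_f=Jc_f$ for every face $f$, inner or outer. If the edge oriented from $a$ to $a'$ has the face $f$ on its left and $f'$ on its right, convexity of $\varphi$ gives
\begin{equation}\label{parallel}
b_{f'}-b_f=\lambda\,(a'-a)\qquad\text{with }\lambda>0.
\end{equation}
In particular we can take $b_i=M(p_{i+1}-p_i)+O(1)$ with $M$ large, so that
\begin{equation}\label{extreme}
x_{i+1}(b_i)>x_{i+1}(b_f)\qquad\text{for every face }f\neq i.
\end{equation}

\paragraph{The block}
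In $\R^4$, with coordinates $x_0,x_1,x_2,x_3$, consider the \emph{base vertices} $\hat a=(0,a)$, where $a$ is a vertex of $\calD$, and the \emph{top vertices} $\hat b_f=(1,b_f)$. They lie in two parallel planes of the affine 3-space $\{x_0+x_1+x_2+x_3=1\}$. The \emph{block} consists of the following tetrahedra:
\begin{itemize}
\item For each triangle $f$ of $\calD$, the cone over $f$ with apex $\hat b_f$;
\item For each vertex $a$ and each triangle of $C_a$, the cone with apex $\hat a$ over the corresponding three top vertices;
\item For each edge $e=aa'$, with faces $f$ and $f'$, the tetrahedron $\sigma_e=\{\hat a,\hat a',\hat b_f,\hat b_{f'}\}$.
\end{itemize}
Every point of these tetrahedra has the form
\begin{equation}\label{point}
s\,(1,Jc)+t\,(0,a),\qquad s,t\geqslant0,\quad s+t=1,\quad c\in\partial\varphi(a).
\end{equation}
Each triangle of the block belongs to two tetrahedra, except for the triangles of $\calD$, those of the top, and the six \emph{wall} triangles $\{\hat p_i,\hat p_{i+1},\hat b_i\}$ and $\{\hat p_i,\hat b_{i-1},\hat b_i\}$. These exceptional triangles form two discs and an annulus, whose union is an abstract sphere $S$.

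\begin{lemma}\label{lem:sphere}
The tetrahedra can be oriented so that the sum of their boundaries is a fundamental cycle of $S$, the $\sigma_e$ have volume zero, and all the others have positive volume. Moreover $S$ is embedded, that is, it is a geometric simplicial complex.
\end{lemma}

\begin{proof}
Replace $J$ for a moment by the rotation $R_\theta$ of angle $\theta\in[0,\pi/2]$. Suppose that two pairs $(a,c)$ and $(a',c')$ give the same point in~(\ref{point}), with $s,t>0$. Then $t(a-a')=-sR_\theta(c-c')$, whence
$$t\,\langle a-a',c-c'\rangle=-s\cos\theta\,|c-c'|^2.$$
For $\theta<\pi/2$, inequality~(\ref{monotone}) forces the pairs to coincide. In this case all the tetrahedra are non-degenerate, and an interior point of one of them determines the pair and hence the tetrahedron. So their interiors are disjoint. If we orient them positively, the triangles shared by two of them cancel, and the boundary is a fundamental cycle of $S$. As $\theta$ tends to $\pi/2$ the cones stay non-degenerate, while the $\sigma_e$ become flat by~(\ref{parallel}).

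For $\theta=\pi/2$, two distinct pairs giving the same point have $a\ne a'$ and $c\ne c'$, and give equality in~(\ref{monotone}). So both lie in $e\times e^*$ for one edge $e$. The pairs describing the wall are those with $a\in p_ip_{i+1}$ and $c=c_i$, and those with $a=p_i$ and $c\in c_{i-1}c_i$. The ones lying in a given $e\times e^*$ all have the same $c$. Hence the wall is embedded for $0<x_0<1$. The base and the top are embedded in the planes $x_0=0$ and $x_0=1$.
\end{proof}

We call $\hat p_i\hat b_i$, for $i=1,2,3$, the \emph{free edges} of the block. They are edges of $S$.

\begin{lemma}\label{lem:diagonals}
Each $\sigma_e$ is a trapezoid having $e$ as a side. Each of its diagonals either is a free edge or is the intersection of the vertex sets of $\sigma_e$ and of some other $\sigma_{e'}$.
\end{lemma}

\begin{proof}
With the notation of~(\ref{parallel}) we have $\lambda\hat a+\hat b_{f'}=\lambda\hat a'+\hat b_f$. So $\sigma_e$ is a trapezoid, and its diagonal at $\hat a$ goes to the face $f'$ on the right of the edge oriented away from $a$. If $f'$ is the outer face $i$, then $a=p_i$ and the diagonal is a free edge. Otherwise let $e'$ be the other edge of the triangle $f'$ at $a$. Then $\sigma_{e'}$ contains $\hat a$ and $\hat b_{f'}$. It has no other vertex in common with $\sigma_e$, because at least three faces surround $a$.
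\end{proof}

\paragraph{Room at the free edges}
Consider the open convex cones
$$U_i=\{u\in\R^3:\ x_{i+1}(u)>0,\ x_{i+2}(u)<0\},$$
and let $W_i\subset\R^4$ be the set consisting of $\hat p_i$, of $\hat b_i$, and of the vectors $(0,u)$ with $u\in U_i$. By a \emph{combination} we mean a linear combination with non-negative coefficients.

\begin{lemma}\label{lem:room}
\begin{enumerate}
\item If a combination of the vertices of one simplex of the block equals a combination of elements of $W_i$, then the latter involves only $\hat p_i$ and $\hat b_i$.
\item If a combination of elements of $W_i$ equals a combination of elements of $W_{i+1}$, then all the coefficients vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $i=1$ and suppose, on the contrary, that
$$s\,(1,Jc)+t\,(0,a)=\beta\,\hat b_1+\gamma\,\hat p_1+(0,u)$$
with $s,t\geqslant 0$, $c\in\partial\varphi(a)$ and $u\in U_1$. Here $Jc$ is a convex combination of the $b_f$. Comparing first coordinates we get $\beta=s$. Denote by a bar the projection to the coordinates $(x_2,x_3)$, which kills $p_1$ and is an orientation-preserving isomorphism on $E$. Set $\xi=t\,\overline{(a-p_1)}$ and $\zeta=s\,\overline{(Jc-b_1)}$. Then $\xi+\zeta=\bar u$.

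Since $c_1\in\partial\varphi(p_1)$, inequality~(\ref{monotone}) gives $\det(\xi,\zeta)\geqslant0$, that is,
$$\xi_2u_3-\xi_3u_2=\det(\xi,\bar u)\geqslant0.$$
But $\xi_2,\xi_3\geqslant0$ and $u_2>0>u_3$, so $\xi=0$. Then $\zeta_2=u_2>0$, against~(\ref{extreme}).

For (2) use~(\ref{extreme}) to choose $h$ with $x_{i+2}(b_i)<h<x_{i+2}(b_{i+1})$. The linear form $x_{i+2}-hx_0$ vanishes on $\hat p_i$ and $\hat p_{i+1}$, is negative on the rest of $W_i$, and is positive on the rest of $W_{i+1}$. So only $\hat p_i$ and $\hat p_{i+1}$ can occur, and they are linearly independent.
\end{proof}

\section{Assembling nine blocks}\label{sec:assembly}

In this section we place nine blocks in space so that each free edge of each block is a base edge of another one. Every block will be very small, apart from three long spikes which reach the edges it has to protect. The only statement used afterwards is Theorem~\ref{teo:model}.

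\paragraph{Centres}
The blocks are indexed by $\mathbb{Z}/3\times\{1,2,3\}$. We say that $(g,h)$ \emph{pins} $(g',h')$ if $g=g'+1$. So every index $k$ pins three indices and is pinned by three others, which we call $k_1,k_2,k_3$.

\begin{lemma}\label{lem:centres}
There are nine points $Q_k\in\R^3$, no four coplanar, and for each $k$ a basis $p^k_1,p^k_2,p^k_3$, such that in the coordinates of this basis:
\begin{itemize}
\item $Q_l-Q_k$ has positive coordinates whenever $k$ pins $l$;
\item $Q_{k_i}-Q_k\in U_i$ for $i=1,2,3$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a horizontal triangle with vertices indexed by $g$, and put $Q_{(g,h)}$ at height $h$ above the vertex $g$. Fix $k$ and set $u_i=Q_{k_i}-Q_k$. The $u_i$ are pairwise independent and span a vertical plane. The three vectors $Q_l-Q_k$ lie strictly on one side of this plane, so there is a linear form $\lambda$ which is positive on them and zero on the $u_i$. Choose linear forms $\mu_m$ with $\mu_m(u_{m-1})=1$ and $\mu_m(u_{m+1})=-1$. For small $t>0$ the forms $x_m=\lambda+t\mu_m$ satisfy all the required inequalities. These are strict, so we can perturb the forms to be independent and the points so that no four are coplanar.
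\end{proof}

Let $\Gamma_0$ be the graph formed by the segments $Q_jQ_k$ with $j$ pinning $k$. It is embedded in $\R^3$. The block $k$ will be built using the basis $p^k_1,p^k_2,p^k_3$.

\paragraph{Bases of the blocks}
For a small $\delta>0$ set $P_{k,i}=Q_k+\delta p^k_i$. Suppose $j=k_i$, and project $Q_k$ and $P_{k,i}$ from $Q_j$ to the triangle $\Theta$ of the block $j$. That is, take the positive multiples of $Q_k-Q_j$ and $P_{k,i}-Q_j$ which lie in $\Theta$. We get a \emph{special pair} of interior points of $\Theta$. They are distinct, because no element of $U_i$ is parallel to $p_i$. Each block has three special pairs, and as $\delta\to0$ they shrink to three distinct points.

For small $\delta$ we can choose the datum $(\calD,\varphi)$ of each block so that \emph{every special pair is an edge, and no edge joins two different special pairs}. To see this, fix small disjoint neighbourhoods of the three limit points. Fix also a finite set in the interior of $\Theta$, not containing the limit points, and so dense that every disc meeting two of these neighbourhoods has a point of the set in its interior. Take the Delaunay subdivision of this set together with the special pairs and the corners of $\Theta$, and refine it by a small generic change of the heights. For small $\delta$ the disc having a special pair as a diameter contains no other vertex, so the pair is an edge. No empty disc passes through two different pairs, so no edge joins them.

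We now fix $\delta$, small in terms of the centres and the bases only, and with it the nine blocks of Section~\ref{sec:blocks}.

\paragraph{Placing the vertices}
Let $\varepsilon>0$ be much smaller still. We place the vertices of all the blocks in $\R^3$ as follows:
\begin{itemize}
\item The top vertex $\hat b_i$ of the block $k$ goes to $Y_{k,i}=Q_k+\varepsilon b_i$;
\item A base vertex $\hat a$ of the block $j$ goes to $Q_j+\delta a$, unless it is special. In particular $\hat p_i$ goes to $P_{j,i}$. If $j=k_i$, the special vertices obtained by projecting $Q_k$ and $P_{k,i}$ go to $Y_{k,i}$ and $P_{k,i}$ respectively;
\item To each edge $e$ of the base of the block $j$ we assign a plane $H_e$ through its two placed ends. If $e$ is the side $p_ip_{i+1}$, we require $H_e$ to contain $Y_{j,i}$. Otherwise we require it to contain $Q_j+\varepsilon b_f$, for one of the two faces $f$ of $e$;
\item For each triangle $f$ of the base, the top vertex $\hat b_f$ goes to the common point $z_f$ of the planes of the three edges of $f$.
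\end{itemize}
So the four vertices of $\sigma_e$ lie in $H_e$, and the $i$-th free edge of the block $k$ is a base edge of the block $k_i$.

To see that this makes sense, and to control the result, we look closely at $Q_j$. Represent the point $Q_j+x$ by any positive multiple of the vector $(\varepsilon,x)\in\R^4$. This preserves, up to one global sign, the signs of all volumes, and it preserves the signs in all affine relations. The point $Q_j+\varepsilon b$ is represented by $(1,b)$. A point tending to $Q_j+x$, with $x\neq0$, has a representative tending to $(0,x)$. Hence, as $\varepsilon\to0$, the placed base vertices of the block $j$ tend to the vectors $\hat a$, and each $H_e$ tends to the plane of the trapezoid $\sigma_e$. The three limit planes associated with a triangle $f$ carry the lateral faces of the cone over $f$, so they meet transversely at $\hat b_f$. Therefore $z_f$ is well-defined for small $\varepsilon$ and tends to $\hat b_f$. In short, \emph{seen from $Q_j$, the placed block $j$ converges to the block of Section~\ref{sec:blocks}}.

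\begin{prop}\label{prop:placed}
For small $\varepsilon$ the following holds.
\begin{enumerate}
\item In each placed block the $\sigma_e$ are strictly convex quadrilaterals, with the diagonals of Lemma~\ref{lem:diagonals}, and the other tetrahedra have non-zero volumes of the same sign.
\item The nine spheres $S_j$ are embedded and form together a geometric simplicial complex. Two of them meet only if one pins the other, and then only along the common edge.
\item The nine balls bounded by the spheres have disjoint interiors.
\end{enumerate}
\end{prop}

\begin{proof}
Point (1) follows from the convergence just noted and from Lemmas~\ref{lem:sphere} and~\ref{lem:diagonals}.

For (2), suppose that two triangles $X$ and $X'$ do not meet in a common face, for a sequence $\varepsilon\to0$. Then a combination of the vertices of $X$ equals a combination of the vertices of $X'$, where no vertex occurs on both sides and the coefficients have total sum $1$. We can write this relation with the representatives seen from any centre, renormalize it, and pass to the limit along a subsequence. If $X$ and $X'$ belong to the same $S_j$, the limit seen from $Q_j$ contradicts Lemma~\ref{lem:sphere}.

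Assume then that they belong to different blocks. Define the \emph{support} of a simplex of the block $j$ to be $\{j,k\}$ if it has a vertex in the special pair associated with $k$, and $\{j\}$ if it has no special vertex. This is well-defined, because no edge joins different special pairs. A simplex lies within distance $O(\delta)$ of the vertex or edge of $\Gamma_0$ given by its support. Since $\delta$ is small, the supports of $X$ and $X'$ must share an index $k$. We look from $Q_k$.

If one of the triangles does not belong to the block $k$, it belongs to some block $k_i$. Its vertices are then among $P_{k,i}$, $Y_{k,i}$, and points within distance $O(\delta)$ of $Q_{k_i}$. By Lemma~\ref{lem:centres} their limits lie in $W_i$. If neither triangle belongs to the block $k$, the limit relation therefore contradicts Lemma~\ref{lem:room}(2). If $X$ belongs to the block $k$ and $X'$ to the block $k_i$, Lemma~\ref{lem:room}(1) turns the limit relation into a non-trivial one between $X$ and the free edge $\hat p_i\hat b_i$, with no vertex on both sides. This is impossible, because both are simplices of the embedded sphere $S$. Since two blocks have no common vertices other than the ends of a pinned edge, (2) is proved.

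For (3), orient each block so that its volumes are non-negative. The number of its tetrahedra containing a generic point is then the winding number of $S_j$ around that point. So the ball $B_j$ bounded by $S_j$ is covered exactly once by the tetrahedra of the block. In particular $B_j$ lies within distance $O(\delta)$ of the three segments joining $Q_j$ to the centres it pins. For $k\ne j$ the sphere $S_k$ has a vertex outside $B_j$. Indeed, we can take one near $Q_k$ if $j$ does not pin $k$, and one near a centre pinned by $k$ otherwise. Since $S_k\setminus S_j$ is connected, all of it lies outside $B_j$. The same holds with $j$ and $k$ interchanged, and (3) follows.
\end{proof}

\paragraph{Completing the model}
We can now prove the main existence statement.

\begin{teo}\label{teo:model}
There exists a flat model.
\end{teo}

\begin{proof}
Fix $\varepsilon$ as in Proposition~\ref{prop:placed}. Its conclusions persist if we slightly move the base vertices, which include all the $Y_{k,i}$, and the planes $H_e$ of the interior edges. The planes of the sides and the points $z_f$ are then recomputed by the same rules.

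We use this freedom to ensure that $H_e$ contains no vertex outside $\sigma_e$. First put the base vertices in general position. Then a base vertex outside $\sigma_e$ is automatically off $H_e$ if $e$ is a side, and it excludes only one position of $H_e$ if $e$ is interior. Next let $f$ be a triangle not having $e$ as an edge. At most one edge $e'$ of $f$ is a side of $\Theta$. Varying the planes of the interior edges of $f$ leaves $H_e$ fixed and moves $z_f$ through an open subset of $\R^3$, or of $H_{e'}$ if $e'$ exists. We may assume $H_e\neq H_{e'}$, so generically $z_f\notin H_e$. Each of these finitely many conditions is the non-vanishing of a non-zero rational function of the planes, so they can all be met.

Choose a tetrahedron $\Omega$ containing everything in its interior. By Theorem~\ref{bing}, the union of the nine spheres extends to a triangulation of $\Omega$ with unsubdivided boundary. Remove the tetrahedra inside the nine balls and insert the blocks in their place. Then slightly move the remaining new vertices, and those of $\Omega$, off all the planes $H_e$.

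Conditions (1), (2) and (5) of Definition~\ref{def:model} now hold. Condition (3) holds by Lemma~\ref{lem:diagonals} for the diagonals which are not free edges. A free edge of the block $k$ is an interior edge $e$ of the base of some block $k_i$. The trapezoid $\sigma_e$ contains it, and its other two vertices do not belong to the block $k$. So (3) holds for the free edges too.

For (4) we move only the points $z_f$. The point $z_f$ belongs to exactly three flat tetrahedra, those of the edges of $f$. Their volumes are affine functions of $z_f$ whose gradients are non-zero and normal to the three planes $H_e$, hence linearly independent. So we can give $z_f$ a velocity which increases all three volumes. Every flat tetrahedron has one or two vertices of the form $z_f$, and each contributes positively to the derivative of its volume.
\end{proof}

\section{Disconnected flip graphs}\label{sec:graphs}

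This section is devoted to the proof of Theorem~\ref{main}. We begin in dimension three, and we then pass to higher dimensions by taking joins.

\paragraph{Dimension three}
By Theorem~\ref{teo:model} and Proposition~\ref{prop:thicken} there is a set $V$ in general position with a full triangulation containing a lock. By Proposition~\ref{prop:lock} and Corollary~\ref{cor:regular}, this triangulation cannot be joined by flips to a regular one.

To get many classes, cut a tetrahedron into $m$ tetrahedra by repeated one-to-four moves, and put an affine copy of a fixed flat model in each of them. Move the interior points of each copy by a small generic affine map, so that the planes of its flat tetrahedra avoid all the other points. The union is again a flat model. Proposition~\ref{prop:thicken} gives a set $V$ of $O(m)$ points, and a full triangulation containing $m$ locks $\calL_1,\ldots,\calL_m$, one in each of the $m$ tetrahedra.

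Inside any of these tetrahedra we can replace the triangulation by the Delaunay triangulation of the points it contains. By Corollary~\ref{cor:regular} this destroys the corresponding lock, and it does not affect the others. So every subset of $\{1,\ldots,m\}$ occurs as $\{i:\ \calL_i\subset\calT\}$ for some full triangulation $\calT$. Since flips are reversible, Proposition~\ref{prop:lock} shows that this subset depends only on the flip class of $\calT$. Hence there are at least $2^m$ classes.

\paragraph{Higher dimensions}
Let $d\geqslant4$, and take $V$ as above, with convex hull the tetrahedron $\Omega$. Choose the origin $o$ of $\R^3$ generically in the interior of $\Omega$, very close to one of its vertices. Then the elements of the locks are still thin in $V\cup\{o\}$. In $\R^d=\R^3\times\R^{d-3}$ take the vertices $w_0,\ldots,w_{d-3}$ of a simplex of $\R^{d-3}$ containing the origin in its interior.

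The join of a full triangulation $\calT$ of $V$ with the boundary of this simplex is a full triangulation of $V'=V\cup\{w_0,\ldots,w_{d-3}\}$. The convex hull of $V'$ is a simplicial polytope, and the points of $V'$ which are not its vertices are interior. So these finitely many joins remain triangulations after a small perturbation of $V'$ into general position.

Set $F=\{w_1,\ldots,w_{d-3}\}$, and let $\sigma$ belong to a lock $\calL$. Before the perturbation, the affine relation on $Z=\sigma\cup F\cup\{c\}$ is unique up to a factor. If $c\in V$, it is the relation on $\sigma\cup\{c\}$. If $c=w_0$, it is the relation on $\sigma\cup\{o\}$, with $o$ written as a convex combination of the $w_i$. In both cases it has opposite signs on the two diagonals of $\sigma$, and this remains true after the perturbation.

Now suppose that a triangulation contains all the simplices $\sigma\cup F$ with $\sigma\in\calL$, and that a flip on $Z$ removes one of them. With the notation of the proof of Proposition~\ref{prop:lock}, the triangulation contains $Z\setminus\{c\}$, $Z\setminus\{q\}$ and $Z\setminus\{s\}$. These three simplices close up around the codimension-two face $F\cup\{p,r\}$. This leaves no room for $\sigma'\cup F$, where $\sigma'\in\calL$ meets $\sigma$ in $pr$ only. So the family $\{\sigma\cup F:\ \sigma\in\calL\}$ survives every flip. As in Corollary~\ref{cor:regular}, no regular triangulation contains it. The count of the classes is unchanged, and Theorem~\ref{main} is proved.\hfill$\square$

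\begin{rem}
All the conditions we have imposed on the final point set are open, so the points can be taken with integer coordinates. We have not tried to estimate their number.
\end{rem}

\section{Hyperbolic manifolds}\label{sec:hyp}

In this section we prove Theorem~\ref{hyp}. There is one new difficulty. The vertex set in the universal cover is infinite, so a tetrahedron cannot be thin with respect to all of it. We get around this by installing so many locks that they leave no room for long edges.

Let $N=\Hy^3/\Gamma$ be closed, and use the projective model of $\Hy^3$. A \emph{geodesic triangulation} of $N$ is a $\Gamma$-invariant locally finite triangulation of $\Hy^3$ by compact geodesic tetrahedra. Given its vertex set $V$, a \emph{geometric move} is a flip on five points of $V$ in general position, performed on all their $\Gamma$-translates at once, whose result is again a geodesic triangulation. This includes the geometric two-to-three and three-to-two moves, and also the removal and reinsertion of points of $V$.

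\paragraph{Screens}
Fix a flat model in a tetrahedron $\Omega$. By a \emph{copy} we mean an affine image of it. We say that a line \emph{crosses} a quadrilateral if it meets it transversely at an interior point.

\begin{lemma}\label{lem:screen}
Let $K$ be a compact subset of the interior of a tetrahedron $\Delta\subset\R^3$. There are finitely many disjoint copies in the interior of $\Delta$ such that every half-line starting in $K$ crosses a flat tetrahedron of one of them.
\end{lemma}

\begin{proof}
Take five strictly nested tetrahedra in the interior of $\Delta$, all containing $K$ in their interior. Five generic lines have no common transversal, so we may assume that no line meets an edge of each of the five. Then every half-line starting in $K$ passes transversely through one of their twenty open faces. The set of these half-lines is compact, so we can replace each open face by a compact subset of it.

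Fix a flat tetrahedron $\sigma$ of the model. Cover each of the compact subsets by the interiors of finitely many small affine images of $\sigma$ lying in the face. Push these images off the face by small distinct amounts. By compactness, every half-line still crosses one of them. Finally extend each image to a copy, compressed so strongly in the direction normal to the face that the copies are disjoint. This is possible if the images were taken small enough, since each copy then stays close to the compact subset it was meant to cover.
\end{proof}

\paragraph{Proof of Theorem~\ref{hyp}}
Take a fine geodesic triangulation $\calT_0$ of $N$, and perturb it so that no four vertices of the star of a vertex are coplanar. Its 2-skeleton then contains no complete geodesic. Indeed, such a geodesic could not pass across the interior of an edge, because adjacent triangles are not coplanar. So it would be a union of edges, and two consecutive ones would be collinear. By compactness there are $L_0>0$ and a compact subset $K$ of the union of the open tetrahedra of $N$ such that every geodesic segment of length $L_0$ meets $K$.

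Apply Lemma~\ref{lem:screen} in one lift $\Delta$ of each tetrahedron of $\calT_0$, and extend equivariantly. We find $L>0$ such that every geodesic segment of length $L$ crosses a flat tetrahedron of some copy. By compactness the angles of crossing, and the distances of the crossing points from the sides of the quadrilaterals and from the ends of the segments, can be taken bounded away from zero. So the property survives small perturbations.

Perturb each copy by a small generic affine map $A$ of its chart. We can arrange that the plane of a flat tetrahedron $\sigma$ contains no vertex of $\calT_0$ or of a copy within distance $L+1$ of $\sigma$, other than those of $\sigma$. The only case which is not immediate is that of a plane $A(H)$ and a point $\gamma(Av)$ coming from the same copy, with $\gamma\in\Gamma\setminus\{1\}$. Here we can vary $A$ keeping $Av$ fixed, and the planes $A(H)$ so obtained have no common point, except possibly $Av$. Since $\gamma(Av)\neq Av$, the coincidence is not generic. Now fill the rest of each $\Delta$ by Theorem~\ref{bing}, and move the new vertices and their nearby translates off the same planes. We have obtained a flat model in each $\Delta$.

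Apply Proposition~\ref{prop:thicken} to all these models, with a very small motion. We get a geodesic triangulation $\calT$ of $N$, with vertex set $V\subset\Hy^3$, and a $\Gamma$-invariant family $\calL$ of formerly flat tetrahedra, such that:
\begin{itemize}
\item Each $\sigma\in\calL$ is thin with respect to the points of $V$ within distance $L$ of it;
\item Every geodesic segment of length $L$ passes transversely through the disc formed by two faces of some $\sigma\in\calL$ sharing a diagonal.
\end{itemize}
By the second property, in any geodesic triangulation containing $\calL$ all edges are shorter than $L$. Suppose that a geometric move on such a triangulation removes $\sigma\in\calL$, and let $c$ be the fifth point involved. Then $c$ lies in $\sigma$ or is joined by an edge to a vertex of $\sigma$, so it is within distance $L$ of $\sigma$. By the first property the proof of Proposition~\ref{prop:lock} applies and gives a contradiction. Hence every triangulation reached from $\calT$ contains $\calL$.

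Finally, let $V_0\subset V$ be the vertex set of one copy and let $\calL_0$ be its lock. We may assume that no five points of $V_0$ lie on a hyperbolic sphere. If a subdivision of the Delaunay decomposition of $V$ contained $\calL_0$, each element of $\calL_0$ would be inscribed in a sphere enclosing no point of $V_0$. In the projective model, the exterior of a hyperbolic sphere is the set where $-\sqrt{1-|x|^2}$ exceeds some affine function. So $\calL_0$ would be contained in the regular triangulation of $V_0$ defined by these heights, against Corollary~\ref{cor:regular}.\hfill$\square$

\end{document}
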